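\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\bC}{\mathbf C}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bP}{\mathbf P}
\newcommand{\bH}{\mathbf H}
\newcommand{\rH}{\mathrm H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\dra}{\dashrightarrow}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\fg}{fib.gen}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Low-degree images of hypersurfaces]{The rationality problem for low-degree images\\ of hypersurfaces}
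\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a very general complex hypersurface of degree $d$ and any positive dimension. We prove that the target of a dominant rational map from $X$ of degree less than $d-3\sqrt d$ is never retract rational, ruled, or stably birational to a variety of smaller dimension. The bound is asymptotically optimal. We also find the exact fibering genus and degree of irrationality of certain Fano complete intersections, in all large dimensions. The proofs rest on a congruence for correspondences along a chain of hypersurfaces, each of which is the fixed divisor of a reflection on the next.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complex projective variety of dimension $n$. Its \emph{degree of irrationality} $\irr(X)$ is the least degree of a dominant rational map $X\dra\bP^n$. Its \emph{fibering genus} $\fg(X)$ is the least genus of the generic fiber of a fibration in curves birational to $X$. For a smooth hypersurface of degree $d\ge3$, projection from a point and, if $X$ contains one, from a line give
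\[
\irr(X)\le d-1,\qquad \fg(X)\le\binom{d-2}{2}.
\]
It is now known that very general hypersurfaces of degree $\ge4$ are irrational in every dimension. One may then ask whether they stay \emph{far} from rational when $n$ is arbitrarily large compared with $d$. We show that they do.

\begin{theorem}\label{thm:main}
Let $X\subset\bP^{n+1}_{\bC}$ be a very general hypersurface of degree $d$, with $n\ge1$. Let $X\dra W$ be a dominant, generically finite rational map of degree less than $d-3\sqrt d$. Then $W$ is not retract rational, not ruled, and not stably birational to a variety of smaller dimension.
\end{theorem}

The number $d-3\sqrt d$ cannot be replaced by anything larger than $d-1$. In particular $\irr(X)/d\to1$ as $d\to\infty$, uniformly in $n$. After adding quadratic equations, we obtain exact values.

\begin{theorem}\label{thm:exact}
Let $d\ge3$ and $2^r\ge d^2$. Let $X$ be a very general complex complete intersection of $r$ quadrics and one hypersurface of degree $d$, of dimension large enough that it contains a linear space $\bP^{r+1}$. Then
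\[
\fg(X)=\binom{d-2}{2}\qquad\text{and}\qquad\irr(X)=d-1 .
\]
\end{theorem}

The lower bounds in Theorem~\ref{thm:exact} hold for hypersurface sections of any smooth variety whose curve sections have large enough genus and gonality; see Theorem~\ref{thm:sections}.

We recall the earlier results for a very general hypersurface $X$. Koll\'ar \cite{Kol95} proved that $X$ is not ruled when $d\ge2\lceil(n+3)/3\rceil$. Stable irrationality was proved in a slightly larger range by Totaro \cite{Tot}, and for $n\ge3$, $d\ge\log_2n+2$ by Schreieder \cite{Sch}. Hotchkiss \cite{Hot} removed the dependence on $n$: for $d\ge5$ there is no decomposition of the diagonal, so $X$ is not retract rational. B\"ohning--von Bothmer--Pirutka--Zhang \cite{BBPZ} extended this to $d=4$. On the quantitative side, $\irr(X)=d-1$ when $d\ge2n+1$ \cite{BDELU}. The first large lower bounds for Fano hypersurfaces are due to Chen--Stapleton \cite{CS} for $\irr$, and to Chen--Church--Ji--Stapleton \cite{CCJS} for $\fg$. Most recently, Fiammengo \cite{Fia} showed that a map from $X$ to a ruled variety has degree at least $\min\{p,(p+1)\lfloor d/p\rfloor-n\}$ for each prime $p\le d$. That bound is empty once $n\ge3d/2$.

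Our results have limits. Theorem~\ref{thm:main} says nothing for $d\le10$, and in particular does not settle the stable rationality of cubics. It does not determine $\irr(X)$ exactly. Unlike \cite{Hot}, we work only in characteristic $0$, and we do not obstruct a decomposition of the diagonal.

\subsection{Overview of the proof}

We call a rational map \emph{negligible} if it is $R$-equivalent to a map which is not dominant. If $W$ has one of the three properties in Theorem~\ref{thm:main}, every map to $W$ is negligible. So the task is to bound the degree of a negligible dominant map.

\subsubsection{General machinery}
Degenerate $X$ to a union $Y_1\cup Y_2$ with double locus $D$. In Theorem~\ref{thm:fold} we show that a negligible map on $X$ behaves in one of two ways. It may fold the edge of the dual complex joining $Y_1$ and $Y_2$, and then a second component maps to the image of $Y_1$. Otherwise, the induced map on $D$ is negligible or factors through some $Y_i$.

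We take for $Y_2$ a cone over a surface of degree $c\approx\sqrt d$. A fold then costs at least $c-2$ sheets, and we conclude by induction on $d$. If there is no fold, a second degeneration produces a negligible map on a hypersurface of degree $d-O(\sqrt d)$ over the function field of a curve.

\subsubsection{Sketch of the construction}
Over a function field we may specialize to a twisted form of the smooth hypersurface
\[
Y_N\colon\quad z^{m+1}+x_0^{m+1}+x_0x_1^m+x_1x_2^m+\dots+x_{N-1}x_N^m=0 .
\]
The twist forces all cycles and fibrations to become invariant under a cyclic group of order $(m+1)m^N$. Its subgroup $\mu_m$ fixes the divisor $Y_{N-1}$, and the quotient acts on $Y_{N-1}$ in the same way. Intersection numbers of invariant correspondences can therefore be computed modulo $m$ by descending to the finite set $Y_0$. The descent loses nothing, however large $N$ is. It shows that a negligible map has degree $\ge m$. With the Riemann--Hurwitz formula, it also shows that a fibration in curves has genus $\ge\binom{m-1}2$.

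\subsection{Outline of the paper}
Section~\ref{sec:neg} treats negligible maps and their degenerations. Section~\ref{sec:con} studies the hypersurfaces $Y_N$. Both theorems are proved in Section~\ref{sec:end}.

\subsection{Notation and conventions}\label{ssec:conv}
Varieties are integral, and all fields have characteristic $0$. A collection of forms is \emph{generic} over a countable field $k_0\subset\bC$ (by default $\bQ$) if its coefficients are algebraically independent over $k_0$. A very general form is generic.

Suppose that $H$ is generic over $k_0$, and that $H_t$ is a form of the same degree over $\bC(t)$ whose coefficients are algebraically independent over $k_0$. Some $k_0$-isomorphism $\bC\cong\overline{\bC(t)}$ carries $H$ to $H_t$. It carries any finite amount of algebraic data (varieties, maps, $R$-equivalences, rational equivalences) to data defined over a finite extension $K$ of $\bC(t)$. We call this \emph{transporting} the data to $H_t$. We then write $K=\bC(T)$, where $T$ is a smooth curve with a point $0$ over $t=0$.

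\subsection{Acknowledgements}
The question was prompted by \cite{Hot}. The complex in \S\ref{ssec:strata} is of the kind introduced by Hotchkiss--Stapleton \cite{HS} to categorify the motivic volume of Nicaise--Shinder \cite{NS}; see also \cite{Bur}. We use cdh cohomology to obtain the functoriality we need. The use of the double locus of a union follows Nicaise--Ottem \cite{NO}, and a fibered stratum also plays a role in \cite{RR}. Specializing maps of low degree is the strategy of \cite{CS,CCJS}. Lemma~\ref{lem:CB} is the classical trace argument, as in \cite{BDELU}. Lemma~\ref{lem:cong} is a form of Smith theory, in the spirit of Rost's degree formula. Strong obstructions for hypersurfaces over nonclosed fields were found earlier, by other means, by Chatzistamatiou--Levine \cite{CL}.

\subsection{AI disclosure}
This paper was written by an AI system.

\section{Negligible maps}\label{sec:neg}

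\subsection{The definition}
For a field $F$, let $\cB_F$ be the category of smooth proper $F$-varieties with birational morphisms inverted. We use the following results of Kahn--Sujatha \cite[Introduction, Theorems 1 and 3]{KS}. The category is unchanged if all smooth varieties are allowed, the projections $Y\times\bP^r\to Y$ become isomorphisms, and
\[
\Hom_{\cB_F}(Y,W)=W(F(Y))/R
\]
for $W$ smooth and proper. We view a singular variety as an object of $\cB_F$ through its smooth locus.

\begin{definition}
A morphism $Y\to W$ in $\cB_F$ is \emph{negligible} if it factors through a variety of dimension less than $\dim W$. Equivalently, it is represented by a nondominant rational map to a smooth proper model of $W$.
\end{definition}

If $W$ has positive dimension and is retract rational, ruled, or stably birational to a variety of smaller dimension, then $\mathrm{id}_W$ is negligible. Hence so is every morphism to $W$.

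Let $Y$ be smooth and projective of dimension $N$, and let $\Gamma$ be an $N$-cycle on $Y\times Y$. It has \emph{degree} $e$ if its pushforward to the first factor is $e[Y]$. It is \emph{degenerate} if each of its components has image of dimension $<N$ in at least one factor.

\begin{lemma}\label{lem:cycle}
Let $Y$ be smooth, projective and geometrically integral over $F$. Let $\phi\colon Y\dra W$ be dominant of degree $e$ and negligible. Then there is an effective cycle $\Gamma\ge\Delta$ of degree $e$ on $Y\times Y$ which is rationally equivalent to a degenerate cycle.
\end{lemma}

\begin{proof}
Take $W$ smooth and proper, and put $L=F(Y)$. The transposed graph of $\phi$ gives a map $\phi^*\colon\CH_0(W_L)\to\CH_0(Y_L)$. The point $\phi\in W(L)$ lies over the generic point of $W$. So $\phi^*[\phi]$ is represented by an effective zero-cycle of degree $e$ containing the tautological point. Let $\Gamma$ be its closure.

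The point $\phi$ is $R$-equivalent to a point defined over a subfield $L_0\subset L$ of transcendence degree $<\dim Y$ over $F$. Hence $\phi^*[\phi]$ comes from $\CH_0(Y_{L_0})$. No closed point of $Y_{L_0}$ lies over the generic point of $Y$. The localization sequence now gives the claim.
\end{proof}

\subsection{Cohomology of the special fiber}\label{ssec:strata}
Let $(T,0)$ be a pointed smooth complex curve, which we may shrink, and let $K=\bC(T)$. A \emph{model} of a $K$-variety $Y$ is a smooth complex variety $\cY$, proper over $T$, with a birational identification of its generic fiber with $Y$. It is \emph{snc} if the reduced fiber $\cY_0$ has simple normal crossings.

Let $\Phi$ be a contravariant functor from $\cB_\bC$ to abelian groups. We regard it as an additive presheaf on smooth complex schemes. It defines a sheaf in the cdh topology on complex schemes of finite type.

\begin{proposition}\label{prop:cdh}
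The groups $\bH^i(Y,\Phi)=\rH^i_{\mathrm{cdh}}(\cY_0,\Phi)$ do not depend on the model, and define contravariant functors on $\cB_K$. For an snc model with components $E_a$, they are computed by the alternating \v Cech complex
\[
\bigoplus_a\Phi(E_a)\longrightarrow\bigoplus_{a<b}\Phi(E_a\cap E_b)\longrightarrow\cdots .
\]
For a morphism of snc models $\cY\to\cW$, pullback is the \v Cech refinement map attached to any rule $\alpha$ which assigns to each $E_a$ a component of $\cW_0$ containing its image.
\end{proposition}

\begin{proof}
The presheaf $\Phi$ inverts dense open immersions, blowups and projective bundles of smooth varieties. It therefore has the Mayer--Vietoris property for Nisnevich squares and for blowups with smooth center. In characteristic $0$, these two properties imply cdh descent on smooth schemes \cite[\S3]{CHSW}. So for $U$ smooth, $\rH^i_{\mathrm{cdh}}(U,\Phi)$ equals $\Phi(U)$ for $i=0$ and vanishes for $i>0$. The $E_a$ form a cdh cover with smooth intersections, which proves the assertions about \v Cech complexes.

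Projective bundles over arbitrary bases also induce isomorphisms on cdh cohomology. This follows from the smooth case by resolution of singularities, Mayer--Vietoris and induction on dimension. Now let $\cY'\to\cY$ be the blowup of a model along a smooth center $Z$. Then $\cY'_0\to\cY_0$ is an isomorphism away from $Z\cap\cY_0$ and a projective bundle over it. By Mayer--Vietoris it induces an isomorphism on cohomology.

By Hironaka, any birational morphism of models $\cY'\to\cY$ is dominated by a tower of such blowups $\cY''\to\cY$. Thus every birational morphism of models is injective on cohomology. Applying this also to $\cY''\to\cY'$ shows that it is bijective. Any morphism of smooth proper $K$-varieties extends to suitable models. We obtain functors which invert birational morphisms, as required.
\end{proof}

For a complex variety $V$, let $\Phi_V(U)$ be the free abelian group on $\Hom_{\cB_\bC}(U,V)$, modulo the subgroup generated by the negligible morphisms. This is a contravariant functor, and $\Phi_V(U)=0$ unless $U$ dominates $V$. By counting the dimensions of strata,
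\begin{equation}\label{eq:vanish}
\bH^i(A,\Phi_V)=0\qquad\text{if }\dim A<\dim V+i.
\end{equation}

\subsection{Folding an edge}
Let $\cY$ be a possibly singular variety, proper and flat over $T$, with generic fiber $Y$. An \emph{edge} of $\cY$ consists of two components $Y_1\ne Y_2$ of $\cY_0$ and a component $D$ of $Y_1\cap Y_2$, such that the completed local ring of $\cY$ at the generic point of $D$ has the form
\[
\bC(D)[[x,y,\varpi]]/(xy-\varpi^\ell).
\]
Here $\varpi$ is a local parameter at $0\in T$.

\begin{theorem}\label{thm:fold}
Let $(Y_1,Y_2,D)$ be an edge, and let $\phi\colon Y\dra W$ be dominant and generically finite over $K$. There are dominant, generically finite maps of complex varieties
\[
\phi_1\colon Y_1\dra V,\qquad\phi_D\colon D\dra D',\qquad\deg\phi_D\le\deg\phi_1\le\deg\phi,
\]
such that $\phi_1$ is negligible if $\phi$ is, and at least one of the following holds.
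\begin{enumerate}
\item There is a variety $E$, birational to $Y_2$ or to $D\times\bP^1$, and a dominant map $E\dra V$ of degree at most $\deg\phi-\deg\phi_1$.
\item The map $\phi_D$ is negligible, or factors in $\cB_\bC$ through $Y_1$ or $Y_2$.
\item The map $\phi^*\colon\bH^1(W,\Phi_{D'})\to\bH^1(Y,\Phi_{D'})$ is nonzero.
\end{enumerate}
If $\phi$ is negligible, then \textup{(3)} does not occur.
\end{theorem}

\begin{proof}
The valuation of $Y_1$ restricts to a divisorial valuation of $K(W)$. Choose an snc model $\cW$ on which it is given by a component $V$ of $\cW_0$. This defines $\phi_1$. The valuation of $D$ on $\bC(Y_1)$ restricts to a divisorial valuation of $\bC(V)$. After blowing up $\cW$ it is given by a divisor $D'\subset V$, which defines $\phi_D$. The degree bounds are the fundamental inequality for extensions of valuations. Blowing up $D'$ if necessary and resolving again, we may assume that $D'$ is a connected component of $V\cap V'$ for a second component $V'$ of $\cW_0$.

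Choose an snc model $\tilde\cY$ of $Y$ with morphisms to $\cY$ and to $\cW$. Over the generic point of $D$, it is obtained from the minimal resolution of $xy=\varpi^\ell$ by blowing up closed points. Hence there is a chain of distinct components $E_0,\dots,E_k$ of $\tilde\cY_0$, with components $D_i$ of $E_i\cap E_{i+1}$, having the following properties. The ends $E_0$ and $E_k$ are the strict transforms of $Y_1$ and $Y_2$. Each $D_i$ maps birationally to $D$. For $0<i<k$, the generic fiber of $E_i\to D$ is $\bP^1$. In particular, the two inclusions $D_{i-1},D_i\to E_i$ define the same morphism $D\to E_i$ in $\cB_\bC$.

The element $[\mathrm{id}_V]\in\Phi_V(V)$, extended by zero, is a $0$-cocycle on $\cW_0$. If $\phi$ is negligible, its pullback vanishes by \eqref{eq:vanish}. Restricting to $E_0$ gives $[\phi_1]=0$ in $\Phi_V(E_0)$, so $\phi_1$ is negligible. The last assertion of the theorem also follows from \eqref{eq:vanish}.

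If some $E_i$ with $i\ge1$ maps onto $V$, then the fundamental inequality gives (1). Assume that none does, and that (3) fails. We prove (2). Let $\gamma$ be the alternating $1$-cochain on $\cW_0$ whose value on the ordered pair $(V,V')$ is $[\mathrm{id}_{D'}]$ on $D'$, and which vanishes on all other double strata. It is a cocycle, since $\Phi_{D'}$ vanishes on triple strata. Choose the rule $\alpha$ so that $\alpha(E)=V'$ whenever the image of $E$ lies in $V'$.

We compute $\phi^*\gamma$ on the $D_i$. Suppose that $D_i$ maps onto $D'$. The images of $E_i$ and $E_{i+1}$ contain $D'$, so each lies in $V$ or in $V'$. If one of them does not lie in $V'$, it strictly contains the divisor $D'$ of $V$, and so equals $V$. By assumption this happens only for $E_0$. Therefore $\phi^*\gamma$ equals $[\phi_D]$ on $D_0$ and vanishes on $D_i$ for $i\ge1$.

Since (3) fails, $\phi^*\gamma$ is the coboundary of a $0$-cochain $\beta$. Summing along the chain, the interior terms cancel, and
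\[
[\phi_D]=\beta_{E_k}|_D-\beta_{E_0}|_D\quad\text{in }\Phi_{D'}(D).
\]
This group is free on the nonnegligible morphisms. The right side is a combination of morphisms which factor through $Y_1$ or $Y_2$. This proves (2).
\end{proof}

\subsection{Two classical estimates}

\begin{lemma}\label{lem:CB}
Let $B\subset\bP^{r+1}$ be a smooth complex hypersurface of degree $c\ge r+2$, and let $E\dra B$ be dominant. Let $E\dra V$ be dominant of degree $e$, where $V$ is smooth and proper with $\rH^0(V,\Omega^r)=0$. Then $e\ge c-r$.
\end{lemma}

\begin{proof}
Near a general point of $V$, the sheets of $E$ give $e$ holomorphic submersions to $B$. Let $b_1,\dots,b_k$ be the distinct ones, with multiplicities $n_i>0$. Their values at a general point are distinct. If $k\le c-r-1$, some section $\omega$ of $K_B=\cO(c-r-2)$ vanishes at all these values except the first. Then the trace $\sum n_ib_i^*\omega$ is a nonzero holomorphic $r$-form on $V$, a contradiction.
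\end{proof}

A \emph{curve fibration} of an $F$-variety $Y$ is a subfield $L_0\supset F$ of $L=F(Y)$ which is algebraically closed in $L$, with $L/L_0$ of transcendence degree one. Its \emph{genus} is that of $L/L_0$.

\begin{lemma}\label{lem:genus}
Let $L/L_0$ have genus $g$. Let $v$ be a discrete valuation of $L$, nontrivial on $L_0$ and of residue characteristic $0$, whose residue extension has transcendence degree one. Then the residue field of $v$ has genus at most $g$ over its field of constants.
\end{lemma}

\begin{proof}
After a finite extension of $L_0$, an extension of $v$ is given by a component of the special fiber of a semistable model. This component has geometric genus at most $g$, and it covers the original residue curve.
\end{proof}

\section{The construction}\label{sec:con}

\subsection{Setup}
Fix $m\ge2$ and put $b=m+1$. For $N\ge0$, define
\[
Y_N=\Big\{z^b+x_0^b+\sum_{i=1}^Nx_{i-1}x_i^m=0\Big\}\subset\bP_\bC^{N+1}.
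\]
Thus $Y_0$ consists of $b$ points, and $Y_{N-1}=Y_N\cap\{x_N=0\}$. Each $Y_N$ is smooth. Indeed, the partial derivatives in $x_N$ and $x_{N-1}$ force $x_N=0$ at a singular point, which is then a singular point of $Y_{N-1}$.

Let $A_N=\mu_{bm^N}$ act on $Y_N$ by
\[
z\mapsto z,\qquad x_i\mapsto\zeta^{a_i}x_i,\qquad a_i=(-1)^im^{N-i}.
\]
For $N\ge1$, the subgroup $\mu_m$ scales $x_N$ alone. It fixes $Y_{N-1}$ and the point $p=[0:\dots:0:1]$, and acts freely elsewhere. The action of $A_N$ on $Y_{N-1}$ is that of $A_{N-1}$, through $\zeta\mapsto\zeta^m$. A cycle on $Y_N\times Y_N$ is \emph{invariant} if it is fixed by the diagonal action of $A_N$.

Let $\sigma$ multiply $z$ by a primitive $b$th root of unity, and let $\Delta_j$ be the graph of $\sigma^j$. It is invariant, and $\Delta_0=\Delta$. For an $N$-cycle $\Gamma$ on $Y_N\times Y_N$, put
\[
\tau_j(\Gamma)=\Gamma\cdot(\Delta-\Delta_j)\in\mathbf Z .
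\]
The main result of this section is the following.

\begin{theorem}\label{thm:smith}
Let $\Gamma$ be an invariant $N$-cycle on $Y_N\times Y_N$.
\begin{enumerate}
\item If $\Gamma$ is degenerate, then $\tau_j(\Gamma)\equiv0\pmod m$ for all $j$.
\item If $\Gamma\ge\Delta$ and $\tau_j(\Gamma)\equiv0\pmod m$ for all $j$, then $\Gamma$ has degree at least $m$.
\end{enumerate}
\end{theorem}

\subsection{Descending to the fixed divisor}
In this subsection $N\ge1$, and we write $Y=Y_{N-1}$.

\begin{lemma}\label{lem:lef}
Let $\Theta$ be an $N$-cycle on $Y_N\times Y$ or on $Y\times Y_N$. Then every $\tau_j$ vanishes on the pushforward of $\Theta$ to $Y_N\times Y_N$, and on its restriction to $Y\times Y$.
\end{lemma}

\begin{proof}
Let $P(Y_N)\subset\rH^*(Y_N,\bQ)$ be the orthogonal complement of the powers of the hyperplane class, and define $P(Y)$ likewise. Since $\sigma$ fixes these powers, the class of $\Delta-\Delta_j$ lies in $P\otimes P$ on either hypersurface. By the Lefschetz theorem, restriction to $Y$ kills $P(Y_N)$. Its image is thus spanned by powers of the hyperplane class, so pushforward to $Y_N$ kills $P(Y)$. The projection formula gives both claims.
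\end{proof}

Let $\pi$ be the blowup of $Y_N\times Y_N$ along $Y\times Y$ and the point $(p,p)$. Let $g\colon E\to Y\times Y$ be the first exceptional divisor, a $\bP^1$-bundle. For an $N$-cycle $\Gamma$ with no component in $Y\times Y$, let $\tilde\Gamma$ be its strict transform and set
\[
\bar\Gamma=g_*(\tilde\Gamma\cdot E).
\]
The intersection is proper, so this is a well-defined $(N-1)$-cycle supported on $|\Gamma|\cap(Y\times Y)$. It is effective or invariant whenever $\Gamma$ is, and $\bar\Delta$ is the diagonal of $Y$.

\begin{lemma}\label{lem:cong}
If $\Gamma$ is invariant and has no component in $Y\times Y$, then $\tau_j(\Gamma)\equiv\tau_j(\bar\Gamma)\pmod m$.
\end{lemma}

\begin{proof}
The graph $\Delta_j$ meets $Y\times Y$ in the graph $\Delta_j^Y$ of $\sigma^j|_Y$, a smooth divisor of $\Delta_j$. It passes smoothly through $(p,p)$. The blowup formula \cite[Theorem 6.7]{Ful} therefore reads
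\[
\pi^*[\Delta_j]=[\tilde\Delta_j]+[g^{-1}(\Delta_j^Y)]+\kappa,
\]
where the class $\kappa$ is supported over $(p,p)$ and does not depend on $j$. Intersecting with $\tilde\Gamma$ gives
\[
\Gamma\cdot\Delta_j=\tilde\Gamma\cdot\tilde\Delta_j+\bar\Gamma\cdot\Delta_j^Y+\tilde\Gamma\cdot\kappa .
\]
It suffices to show that $m$ divides $\tilde\Gamma\cdot\tilde\Delta_j$.

Let $U$ be the complement in the blowup of $Y\times p$ and $p\times Y$. It contains the proper variety $\tilde\Delta_j$. On the normal bundle of each center, $\mu_m$ acts by scalars through a faithful character. So on $U$ it fixes the two exceptional divisors pointwise and acts freely elsewhere. Hence $U/\mu_m$ is smooth, and $q\colon U\to U/\mu_m$ is finite and flat of degree $m$. An invariant cycle with no component in the exceptional divisors is the pullback of a cycle under $q$. Write $\tilde\Gamma|_U=q^*\Gamma'$ and $\tilde\Delta_j=q^*\Delta'$, where $\Delta'$ has proper support. Then $\tilde\Gamma\cdot\tilde\Delta_j=m\,(\Gamma'\cdot\Delta')$.
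\end{proof}

\subsection{Proof of Theorem~\ref{thm:smith}}
We use induction on $N$. For $N=0$, the only degenerate cycle is zero. The group $A_0$ acts simply transitively on $Y_0$, so an invariant cycle has the form $\sum_{j=0}^{m}e_j\Delta_j$. Suppose that it is $\ge\Delta$ and has degree $\sum e_j<m$. Then $1\le e_0<m$, and some $e_j$ is zero. For that $j$ we get $\tau_j=be_0\equiv e_0\not\equiv0\pmod m$. This proves (2).

Let $N\ge1$ and $Y=Y_{N-1}$. For (1), Lemma~\ref{lem:lef} allows us to discard the components of $\Gamma$ contained in $Y\times Y_N$ or $Y_N\times Y$. Each remaining component projects, in one of the factors, to a subvariety of dimension $<N$ not contained in $Y$. This subvariety meets $Y$ in dimension $<N-1$. So $\bar\Gamma$ is degenerate, and Lemma~\ref{lem:cong} completes the induction.

For (2), we use (1) to discard the degenerate components of $\Gamma$. Then $\bar\Gamma$ is defined, is invariant, and satisfies $\bar\Gamma\ge\Delta$. Its numbers $\tau_j$ are divisible by $m$ by Lemma~\ref{lem:cong}, so it has degree $\ge m$ by induction. The divisor $\pi^*(Y\times Y_N)$ is the sum of $E$ and an effective divisor, and it meets $\tilde\Gamma$ properly. Intersecting and pushing forward to the first factor gives $\deg\Gamma\ge\deg\bar\Gamma$. \qed

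\subsection{Invariant curve fibrations}

\begin{proposition}\label{prop:fib}
For $N\ge1$, every curve fibration $L_0\subset\bC(Y_N)$ which is stable under $A_N$ has genus at least $\binom{m-1}2$.
\end{proposition}

\begin{proof}
The curve $Y_1$ has genus $\binom m2$. Let $N\ge2$, put $Y=Y_{N-1}$, and let $v$ be the valuation of this divisor.

Suppose that $v$ is nontrivial on $L_0$. The residue field of $v|_{L_0}$ has transcendence degree at most $N-2$, and $\bC(Y)$ has transcendence degree at most one over it. So its algebraic closure in $\bC(Y)$ is a curve fibration, which is stable under $A_{N-1}$. We conclude by Lemma~\ref{lem:genus} and induction.

Suppose that $v$ is trivial on $L_0$. Then $L_0$ embeds equivariantly in $\bC(Y)$, with some finite index $e$. In particular $\mu_m$ acts trivially on $L_0$. Thus it acts faithfully on the curve $\bC(Y_N)/L_0$, and fixes the $e$ geometric points given by $v$. By Riemann--Hurwitz, the genus is at least $(m-1)(e-2)/2$. It remains to prove that $e\ge m$.

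Let $\Theta\subset Y_N\times Y$ and $\Gamma\subset Y\times Y$ be the closures of
\[
\Spec\big(\bC(Y_N)\otimes_{L_0}\bC(Y)\big)\qquad\text{and}\qquad\Spec\big(\bC(Y)\otimes_{L_0}\bC(Y)\big).
\]
Both are invariant, and $\Gamma\ge\Delta$ has degree $e$. Over the valuation ring $\cO_v$, the scheme $\Theta$ is the finite \'etale cover $\Spec(\cO_v\otimes_{L_0}\bC(Y))$. Hence the proper intersection $\Theta\cdot(Y\times Y)$ is the sum of $\Gamma$ and an invariant degenerate cycle. By Lemma~\ref{lem:lef} and Theorem~\ref{thm:smith}(1), every $\tau_j(\Gamma)$ is divisible by $m$. Theorem~\ref{thm:smith}(2) gives $e\ge m$.
\end{proof}

\subsection{Twisting over a curve}
Let $C$ be a smooth complex curve, let $F=\bC(C)$, and let $u\in F$ have a simple zero. Put
\[
Y_N(u)=\Big\{z^b+ux_0^b+\sum_{i=1}^Nx_{i-1}x_i^m=0\Big\}\subset\bP_F^{N+1}.
\]

\begin{proposition}\label{prop:twist}
Let $N\ge1$.
\begin{enumerate}
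\item If a cycle $\Gamma\ge\Delta$ on $Y_N(u)\times_FY_N(u)$ is rationally equivalent to a degenerate cycle, then it has degree at least $m$.
\item Every curve fibration of $Y_N(u)$ over $F$ has genus at least $\binom{m-1}2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Embed $F\subset\bC((u))\subset\bC((s))$, where $u=s^{bm^N}$. Over $\bC((s))$, the coordinates $s^{a_i}x_i$ identify $Y_N(u)$ with $Y_N$. The Galois group of $\bC((s))/\bC((u))$ preserves the model $Y_N\times\Spec\bC[[s]]$, and acts on its special fiber as $A_N$. So cycles defined over $F$ specialize to invariant cycles. Specialization preserves effectivity, the diagonal, degree, degeneracy and rational equivalence \cite[\S20.3]{Ful}. Thus (1) follows from Theorem~\ref{thm:smith}.

For (2), extend the fibration to $\bC((s))$ and restrict to it the valuation of the special fiber. The residue field has transcendence degree $N-1$ and is stable under $A_N$. Apply Lemma~\ref{lem:genus} and Proposition~\ref{prop:fib}.
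\end{proof}

The twisted form arises on cones. Suppose that $C$ lies in a projective space with coordinates $w_i$, and that $u=w_1/w_0$ has a simple zero on $C$. Consider the cone over $C$ with additional coordinates $z,x_1,\dots,x_N$. The form
\begin{equation}\label{eq:chain}
H_{\mathrm{ch}}=z^b+w_1w_0^m+w_0x_1^m+x_1x_2^m+\dots+x_{N-1}x_N^m
\end{equation}
cuts out a divisor in this cone whose generic fiber over $C$ is $Y_N(u)$, with $x_0=w_0$.

\section{Conclusion}\label{sec:end}

\subsection{The double locus}
Let $n\ge5$, and let $w_0,\dots,w_3$ be four of the coordinates on $\bP^{n+1}$. Fix integers $c\ge c'\ge3$ and $b\ge3$. Let $G$ and $G'$ be forms in $w_0,\dots,w_3$ of degrees $c$ and $c'$. Let $H$ and $H'$ be forms in all the coordinates, of degrees $b+c'$ and $b$. All these forms, and the auxiliary forms $H_0$ below, are taken jointly generic. Set
\begin{gather*}
B=\{G=0\}\subset\bP^3,\qquad C=\{G=G'=0\}\subset\bP^3,\\
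X_H=\{H=0\},\qquad Z=\{G=H=0\},\qquad S=\{G=G'=H'=0\}\quad\text{in }\bP^{n+1}.
\end{gather*}
The projections $Z\dra B$ and $S\dra C$ have as general fibers smooth hypersurfaces of dimension $n-3\ge2$.

We need three facts about $C$. First, $\gon(C)\ge c(c'-1)$ by Lazarsfeld's bound for complete intersection curves \cite[Exercise 4.12]{Laz}. For the other two, recall that as $G$ varies, the monodromy on $\rH^1(C,\bQ)$ is Zariski dense in the symplectic group \cite[4.4.1]{Del}. Hence the Jacobian $J(C)$ is simple. Also, it is not defined over any algebraically closed field which contains the coefficients of $G'$ and over which $G$ is generic.

\begin{lemma}\label{lem:S}
Let $\psi\colon S\dra S'$ be dominant of degree $e<\gon(C)$. Then $S\dra C$ factors through $\psi$. If $\psi$ is negligible, then $e\ge b-1$.
\end{lemma}

\begin{proof}
Projecting the fibers of $\psi$ to $C$ gives a nonconstant map $S'\dra C^{(e)}$. As $e<\gon(C)$, the map $C^{(e)}\to\mathrm{Pic}^e(C)$ is injective. The general fiber of $S\dra C$ has trivial Albanese variety, so it is contracted by $S\dra C^{(e)}$. The image of $S'$ is therefore a curve $C'$ of positive geometric genus, dominated by $C$. Since $J(C)$ is simple and $g(C)\ge2$, the map $C\to C'$ is birational. This proves the first claim.

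Take $S'$ smooth and proper, so that $S'\to C$ is a morphism, and put $F=\bC(C)$. Every rational curve in $S'_{\bC(S)}$ is contracted in $C$. So if $\psi$ is negligible, then the map of generic fibers $S_F\dra S'_F$ is negligible over $F$. Lemma~\ref{lem:cycle} gives a cycle $\Gamma\ge\Delta$ of degree $e$ on the square of the smooth hypersurface $S_F\subset\bP^{n-2}_F$, rationally equivalent to a degenerate cycle.

Keeping $C$ fixed, transport these data from $H'$ to $H_{\mathrm{ch}}+tH_0$, with $N=n-3$ in \eqref{eq:chain}. The resulting hypersurface over $K(C)$ has smooth reduction $Y_N(u)$ at $0\in T$. Specializing the cycles and applying Proposition~\ref{prop:twist}(1) gives $e\ge b-1$.
\end{proof}

\begin{proposition}\label{prop:Z}
Let $\phi\colon Z\dra Z'$ be dominant and generically finite. Suppose that $\phi$ is negligible, or factors in $\cB_\bC$ through $X_H$. Then $\deg\phi\ge\min\{c(c'-1),\,b-1\}$.
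\end{proposition}

\begin{proof}
We may assume $\deg\phi<\gon(C)$. Keeping $G$ fixed, transport $\phi$ and its factorization from $H$ to $H_t=G'H'+tH_0$. After enlarging $K$ and shrinking $T$, we may assume that $T$ is \'etale over $\Spec\bC[t^{1/\ell}]$ for some $\ell$. The family $\{G=H_t=0\}$ has the edge
\[
Y_1=\{G=H'=0\},\qquad Y_2=\{G=G'=0\},\qquad D=S .
\]
Here $Y_2$ is a cone over $C$. A smooth model of $Y_1$ has trivial Albanese variety, because $B$ and the general fiber of $Y_1\dra B$ do. Theorem~\ref{thm:fold} gives maps $Y_1\dra V$ and $\phi_S\colon S\dra S'$. By Lemma~\ref{lem:S}, $S'$ dominates $C$. We examine the three alternatives.

In case (1), the variety $E$ dominates $C$, and has degree $e<\gon(C)$ over $V$. This gives a nonconstant map $V\dra C^{(e)}\to\mathrm{Pic}^e(C)$. That is impossible, since $Y_1$ dominates $V$.

Case (3) does not occur if $\phi$ is negligible. If $\phi$ factors through $X_{H_t}$, it suffices to show that $\bH^1(X_{H_t},\Phi_{S'})=0$. Let $k_0$ be the algebraic closure of the field generated by the coefficients of $G'$, $H'$ and $H_0$. Resolving the family $\{H_t=0\}$ over $k_0[t^{1/\ell}]$ and pulling back to $T$ gives an snc model whose strata are defined over $k_0$. If a stratum dominated $S'$, then $J(C)$ would be a quotient of its Albanese variety. It would then be defined over $k_0$, which is false because $G$ is generic over $k_0$. Thus $\Phi_{S'}$ vanishes on every stratum.

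So (2) holds. Every morphism $Y_1\to S'$ in $\cB_\bC$ is negligible, since $Y_1$ does not dominate $C$. So is every morphism $Y_2\to S'$, since $Y_2\cong C$ in $\cB_\bC$ and $\dim S'>1$. Hence $\phi_S$ is negligible, and Lemma~\ref{lem:S} gives $\deg\phi\ge\deg\phi_S\ge b-1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Fix $n$. Let $\delta(d)$ be the least degree of a negligible, dominant, generically finite map from a generic hypersurface of degree $d$ and dimension $n$. We prove by induction that
\[
\delta(d)\ge d-3\sqrt d .
\]
This is clear for $d\le10$, where the right side is less than $1$. Let $d\ge11$.

Suppose that $n\le4$. The functor $\rH^0(-,\Omega^n)$ on smooth proper varieties factors through $\cB_\bC$. So the target of a negligible dominant map has no holomorphic $n$-forms. Lemma~\ref{lem:CB}, with $E=B=X$, gives $\delta(d)\ge d-4$, which suffices.

Suppose that $n\ge5$. Put
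\[
c=\big\lceil\tfrac43\sqrt d\,\big\rceil,\qquad c'=\big\lceil\tfrac34\sqrt d\,\big\rceil,\qquad b=d-c-c' .
\]
Then $c\ge5$ and $c\ge c'\ge3$. Since $d\ge11$,
\begin{equation}\label{eq:num}
b-1>d-\tfrac{25}{12}\sqrt d-3\ge d-3\sqrt d>1,\qquad c(c'-1)\ge d-\tfrac43\sqrt d .
\end{equation}
In particular $b\ge3$. Take a negligible map $\phi$ of degree $\delta(d)$, and transport it to the hypersurface $\{GH+tH_0=0\}$. This family has the edge $(X_H,X_G,Z)$, where $X_G$ is the cone over $B$. Apply Theorem~\ref{thm:fold}. Alternative (3) is excluded.

In case (2), note that $X_G\cong B$ in $\cB_\bC$ and $\dim B<\dim Z$. So the induced map on $Z$ is negligible or factors through $X_H$. Proposition~\ref{prop:Z} and \eqref{eq:num} give the desired bound.

In case (1), the map $\phi_1\colon X_H\dra V$ is negligible, so $\deg\phi_1\ge\delta(d-c)$. A smooth proper model of $V$ has no holomorphic $2$-forms, since $X_H$ has none. The variety $E$ dominates $B$, so it has degree at least $c-2$ over $V$ by Lemma~\ref{lem:CB}. Therefore
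\[
\delta(d)\ge\delta(d-c)+c-2\ge d-3\sqrt{d-c}-2\ge d-3\sqrt d,
\]
where the last step uses $\sqrt d-\sqrt{d-c}\ge c/(2\sqrt d)\ge2/3$. \qed

\subsection{Hypersurface sections}

\begin{theorem}\label{thm:sections}
Let $M$ be a smooth complex subvariety of a projective space, of dimension $n+1\ge3$, and let $C$ be a smooth linear curve section of $M$. Let $X$ be the intersection of $M$ with a very general hypersurface of degree $d\ge3$. Then
\[
\fg(X)\ge\min\Big\{g(C),\binom{d-2}2\Big\},
\]
and every dominant, generically finite map from $X$ to a ruled variety has degree at least $\min\{\gon(C),d-1\}$.
\end{theorem}

\begin{proof}
Choose coordinates $(w,y)$, with $y=(z,x_1,\dots,x_{n-1})$, such that $C=M\cap\{y=0\}$ and $u=w_1/w_0$ has a simple zero on $C$. Consider the family
\[
M_t=\{(w,y):w\ne0,\ (w,ty)\in M\}.
\]
By transversality it is smooth along $t=0$, where the fiber is the cone over $C$ minus its vertex. Cut this family by $H_{\mathrm{ch}}+tH_0$, with $b=d$ and $N=n-1$ in \eqref{eq:chain}, and with $H_0$ generic over a field of definition of $M$. The generic fiber is birational to a generic hypersurface section of $M$, so we may transport a map or fibration of $X$ to it. The special fiber has a reduced component $Z$ whose generic fiber over $C$ is birational to $Y_N(u)$. It defines a discrete valuation with residue field $\bC(Z)$.

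Suppose that $X$ has a curve fibration of genus $g<g(C)$. By Lemma~\ref{lem:genus}, $Z$ has a curve fibration $L_0$ of genus at most $g$. Its fibers cannot dominate $C$, so $\bC(C)\subset L_0$. Proposition~\ref{prop:twist}(2) gives $g\ge\binom{d-2}2$.

Suppose that $X$ maps with degree $e<\gon(C)$ to a ruled variety. Then $Z$ maps with degree at most $e$ to a component of the special fiber of a model of the target. That component is ruled by Matsusaka's theorem \cite[IV.1.6]{Kol96}; this is the specialization argument of \cite{CS}. So $\bC(Z)$ has degree at most $e$ over a field $L_0(\xi)$ with $\xi$ transcendental. We may replace $L_0$ by its algebraic closure in $\bC(Z)$. The fibers of this curve fibration have gonality at most $e$, so again $\bC(C)\subset L_0$. We obtain a negligible map of degree at most $e$ from $Y_N(u)$ over $\bC(C)$. Lemma~\ref{lem:cycle} and Proposition~\ref{prop:twist}(1) give $e\ge d-1$.
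\end{proof}

\subsection{Proof of Theorem~\ref{thm:exact}}
Let $M$ be the intersection of the $r$ quadrics, and note that $r\ge4$. A smooth curve section of $M$ has genus $1+2^{r-1}(r-2)>d^2$. Its gonality is at least $2^{r-1}\ge d-1$ by \cite[Exercise 4.12]{Laz}. Theorem~\ref{thm:sections} gives both lower bounds.

For the upper bounds, let $j\in\{0,1\}$, and project from a linear space $\Lambda\cong\bP^{r+j}$ in $X$. Since $X$ is smooth, its blowup along $\Lambda$ is cut out by the residual equations in the blowup of the ambient space. In each $\bP^{r+j+1}\supset\Lambda$, these are $r$ linear equations and one equation of degree $d-1$. They always have a solution, so the blowup of $X$ surjects onto $\bP^{\dim X-j}$. The general fiber is thus a smooth hypersurface of degree $d-1$ in $\bP^{j+1}$. For $j=0$ this gives $\irr(X)\le d-1$, and for $j=1$ it gives $\fg(X)\le\binom{d-2}2$. \qed

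\end{document}
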